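\documentclass[11pt]{article}

\usepackage[reqno]{amsmath}
\usepackage{amssymb, amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem*{clemma}{Comparison Lemma}
\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\g}[1]{\left\langle #1\right\rangle}
\newcommand{\av}[1]{[\![ #1 ]\!]}
\begin{document}

\title{Liouville theorems for self-similar and ancient solutions
of the parabolic Lane--Emden system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We extend the rigidity theorem of Giga and Kohn to the system
$$ U_t-\Delta U=V^p,\qquad V_t-\Delta V=U^q,\qquad p,q\ge1,\quad pq>1,$$
which has no gradient structure.
If $n\ge5$ and $(p,q)$ lies on or below the Sobolev hyperbola, then every
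bounded nonnegative backward self-similar profile in $\R^n$ is constant.
No symmetry, decay or closeness of $p$ and $q$ is assumed.
For radially nonincreasing profiles the result holds in every dimension.
We deduce that a positive ancient solution of type~I is independent of $x$
as soon as one of its blow-down limits is self-similar, and we show that such
a limit always exists if $\min(p,q)=1$ or if $n$ is large.
In these two cases we obtain the classification of Merle and Zaag,
and universal blow-up estimates with the sharp constant,
in the whole subcritical range.
\end{abstract}

\section{Introduction}
\label{intro}

The blow-up theory of the equation $U_t-\Delta U=U^p$ with $p>1$ and
$(n-2)p<n+2$ rests on three Liouville theorems.
There are no positive entire solutions (\cite{Q21}; see \cite{Q16} for
$(n-2)p<n$). Bounded backward self-similar profiles are constant \cite{GK}.
Positive ancient solutions of type~I do not depend on $x$ \cite{MZ}.
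The first theorem determines the rate of blow-up, and the other two determine
its shape. All three proofs use the gradient structure of the equation.

The basic model without this structure is the Lane--Emden system
\begin{equation} \label{LE}
 U_t-\Delta U=V^p,\qquad V_t-\Delta V=U^q .
\end{equation}
Throughout the paper $p\ge q\ge1$, $pq>1$ and
\begin{equation} \label{exponents}
 \alpha:=\frac{p+1}{pq-1},\qquad \beta:=\frac{q+1}{pq-1},\qquad
 \gamma:=\alpha+\beta+1 .
\end{equation}
The pair $(p,q)$ lies on or below the Sobolev hyperbola if
\begin{equation} \label{S}
 \frac1{p+1}+\frac1{q+1}\ge\frac{n-2}{n},
 \qquad\hbox{that is,}\qquad 2\gamma\ge n .
\end{equation}

The first of the three theorems has just been extended to (\ref{LE}).
Using the recent proof \cite{OA} of the elliptic Lane--Emden conjecture,
Guo, Peng, Wang and Yuan \cite{GPWY} excluded positive entire solutions if
$2\gamma>n$ and $q\le2$. This covers all subcritical pairs if $n\ge6$.
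Under the same assumptions, \cite[Corollary 1.2(i)]{GPWY} states that every
positive classical solution in $\Omega\times(T_1,T)$, where
$\Omega\subset\R^n$ is any domain and $T_1\ge-\infty$, satisfies
\begin{equation} \label{univ}
 U^{1/\alpha}+V^{1/\beta}\le C(n,p,q)\bigl((t-T_1)^{-1}+(T-t)^{-1}
  +{\rm dist}^{-2}(x,\partial\Omega)\bigr).
\end{equation}

This paper is concerned with the other two theorems.
The earlier results known to us are perturbative.
Andreucci, Herrero and Vel\'azquez \cite{AHV} and Zaag \cite{Z} treated pairs
$(p,q)$ in an unspecified neighborhood of a subcritical point of the diagonal
$p=q$, where (\ref{LE}) reduces to the scalar equation.
See \cite{GNZ} for further references and for examples of blow-up.

\paragraph{Self-similar solutions.}
Write
\begin{equation} \label{simvar}
 U=(T-t)^{-\alpha}u(y,s),\quad V=(T-t)^{-\beta}v(y,s),\quad
 y=\frac{x}{\sqrt{T-t}},\quad s=-\log(T-t),
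\end{equation}
and set $\cL:=-\Delta+\frac12y\cdot\nabla$. Then (\ref{LE}) becomes
\begin{equation} \label{R}
 u_s+\cL u+\alpha u=v^p,\qquad v_s+\cL v+\beta v=u^q ,
\end{equation}
and the profiles of backward self-similar solutions solve
\begin{equation} \label{P}
 \cL u+\alpha u=v^p,\qquad \cL v+\beta v=u^q\qquad\hbox{in }\ \R^n .
\end{equation}
Let $(u_*,v_*)$ be the positive constant solution, defined by
$\alpha u_*=v_*^p$ and $\beta v_*=u_*^q$.
If $p\ne q$ then $\alpha\ne\beta$, and (\ref{P}) loses even the Hamiltonian
structure of the elliptic Lane--Emden system.
Our main result is that the theorem of Giga and Kohn nevertheless holds up to,
and including, the Sobolev hyperbola.

\begin{theorem} \label{thm1}
Assume \hbox{\rm(\ref{S})} and $n\ge5$. Then $(0,0)$ and $(u_*,v_*)$ are the
only bounded nonnegative classical solutions of \hbox{\rm(\ref{P})}.
\end{theorem}

Condition (\ref{S}) cannot be dropped: if $p=q$ is slightly larger than
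$(n+2)/(n-2)$, then nonconstant bounded positive profiles exist, see \cite{BQ}.
If $n\ge6$ and $2\gamma>n$, then (\ref{univ}) shows that every positive
solution of (\ref{P}) is bounded, so that no assumption at infinity is needed.

In low dimensions we have the following result.

\begin{theorem} \label{thm2}
Assume \hbox{\rm(\ref{S})} and $n\ge1$. A bounded nonnegative classical
solution of \hbox{\rm(\ref{P})} is constant in each of the following cases:

{\rm(i)} $u$ and $v$ are radial and nonincreasing, or more generally
$\nabla u\cdot\nabla v\ge0$;

{\rm(ii)} $q=1$;

{\rm(iii)} $\alpha+\beta\ge\min(n,3)/2$.
\end{theorem}

Both theorems come from the identity (\ref{key}) below.
It contains two terms that are absent from the identity in \cite{GK}.
We combine them into a single term, which is nonnegative by a pointwise
comparison of $u$ and $v$.
The remaining problem is the sign of
$\int|y|^2\,\nabla u\cdot\nabla v\,e^{-|y|^2/4}dy$,
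whose integrand may change sign.
We solve it by two different arguments, each of which bounds the integral from
below by a pointwise nonnegative quadratic form.
For $n\ge5$ the two arguments together cover all admissible exponents.

\paragraph{Ancient solutions.}
Consider positive classical solutions of (\ref{LE}) in $\R^n\times(-\infty,T)$
which are of type~I:
\begin{equation} \label{typeI}
 U(x,t)\le C(T-t)^{-\alpha},\qquad V(x,t)\le C(T-t)^{-\beta}.
\end{equation}
They correspond to bounded positive solutions of (\ref{R}) in $\R^n\times\R$.
A {\it blow-down limit\/} is a locally uniform limit of
$(u,v)(\cdot,\cdot+s_k)$ with $s_k\to-\infty$.
It is {\it self-similar\/} if it does not depend on $s$.

\begin{theorem} \label{thm3}
Assume \hbox{\rm(\ref{S})}. Let $(U,V)$ be a positive ancient solution
satisfying \hbox{\rm(\ref{typeI})}. Assume that $n\ge5$, or that $(U,V)$ is
radial and nonincreasing in $|x|$, or that {\rm(ii)} or {\rm(iii)} of
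Theorem~\ref{thm2} holds.
If at least one blow-down limit is self-similar, then there is $T^*\ge T$
such that
\begin{equation} \label{ODE}
 U(x,t)=u_*(T^*-t)^{-\alpha},\qquad V(x,t)=v_*(T^*-t)^{-\beta}.
\end{equation}
\end{theorem}

For the scalar equation, all blow-down limits are self-similar because of the
energy of Giga and Kohn. For (\ref{R}) the derivative of the natural energy
contains a term without sign, see (\ref{energy}).
We can control this term in two situations.

\begin{theorem} \label{thm4}
There is an absolute constant $n_0\ge10$ with the following property.
Assume \hbox{\rm(\ref{S})}, and let $q=1$ or $2\gamma\ge n_0$.
Then every positive ancient solution satisfying \hbox{\rm(\ref{typeI})}
is of the form \hbox{\rm(\ref{ODE})}.
If $2\gamma>n$, then assumption \hbox{\rm(\ref{typeI})} can be omitted.
\end{theorem}

In particular, if $n\ge n_0$ then Theorem~\ref{thm4} applies to all pairs
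satisfying (\ref{S}). If $q=1$, then (\ref{LE}) is the equation
$(\partial_t-\Delta)^2V=V^p$, and the theorem applies in every dimension
whenever $(n-4)p\le n+4$.

\paragraph{Blow-up estimates.}
Theorem~\ref{thm4} turns (\ref{univ}) into an estimate with the sharp
constant. It also shows that diffusion is negligible at the scale of
blow-up, uniformly in the solution and the domain.

\begin{theorem} \label{thm5}
Assume $2\gamma>n$, and let $q=1$ or $2\gamma\ge n_0$.
For every $\eps>0$ there is $\eta=\eta(n,p,q,\eps)>0$ such that any positive
classical solution of \hbox{\rm(\ref{LE})} in $\Omega\times(T_1,T)$ satisfies
$$\begin{gathered}
 (T-t)^\alpha U\le u_*+\eps,\qquad (T-t)^\beta V\le v_*+\eps,\\
 (T-t)^{\alpha+1}|U_t-V^p|+(T-t)^{\beta+1}|V_t-U^q|\le\eps
\end{gathered}$$
at all points with
$T-t\le\eta\min\bigl(t-T_1,{\rm dist}^2(x,\partial\Omega)\bigr)$.
\end{theorem}

Our results are incomplete in two respects.
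We do not know whether Theorem~\ref{thm1} holds for all pairs (\ref{S})
if $n\le4$. For $p>q>1$ and $2\gamma<n_0$ we cannot exclude ancient solutions
which keep oscillating in the similarity variables.
Estimate (\ref{univ}) is used only in the last assertion of
Theorem~\ref{thm4} and in Theorem~\ref{thm5}.
The other proofs need only standard parabolic theory.

\section{Proofs of Theorems~\ref{thm1} and \ref{thm2}} \label{sec-self}

We first collect some facts on an arbitrary bounded positive solution $(u,v)$
of (\ref{R}) in $\R^n\times\R$, since they are also needed in
Section~\ref{sec-anc}. Set
$$ \delta:=\alpha-\beta,\qquad \sigma:=\beta/\alpha\in(0,1],\qquad
   \ell:=\sigma^{-1/(p+1)},\qquad \mu:=2\gamma-n .$$
We will often use the relations
\begin{equation} \label{rel}
 \gamma=(q+1)\alpha=(p+1)\beta,\qquad \delta=1-(q-1)\alpha\in[0,1],\qquad
 \sigma p=1+1/\alpha .
\end{equation}
Denote $\g{F}:=\int_{\R^n}F\,e^{-|y|^2/4}dy$ and $h:=n-|y|^2/2$. Then
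$$ \g{F\,\cL G}=\g{\nabla F\cdot\nabla G},\qquad
   \g{y\cdot\nabla F}=-\g{hF},\qquad \cL|y|^2=|y|^2-2n .$$

Take $T=0$ in (\ref{simvar}). By (\ref{typeI}) and the Schauder estimates,
$U$, $V$ and their first derivatives in $x$ and $t$ are bounded in $C^{2,1}$
on $\R^n\times[-2,-\frac12]$, uniformly over all rescalings of $(U,V)$.
Hence $u,v$ and their spatial derivatives up to order three are bounded,
while $u_s,v_s$ and their gradients are $O(1+|y|)$.
This justifies the integrations by parts below, except for those involving
negative powers of $u$, which we discuss where they occur.

The next lemma is the analogue for ancient solutions of an inequality known
for stationary and for entire solutions, see \cite{S,NNP}.

\begin{clemma}
We have $v\le\ell u^\sigma$. Equivalently,
$$ W:=\alpha u^{q+1}-\beta v^{p+1}\ge0 .$$
If $W\equiv0$ and $p>q$, then $\nabla u\equiv\nabla v\equiv0$.
\end{clemma}

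{\it Proof.\/}
The function $\phi:=V-\ell U^\sigma$ satisfies
$$ \phi_t-\Delta\phi=\bigl(U^q-\ell\sigma U^{\sigma-1}V^p\bigr)
   -\ell\sigma(1-\sigma)U^{\sigma-2}|\nabla U|^2 .$$
The first bracket vanishes where $\phi=0$ and is negative where $\phi>0$.
Thus $\phi_+$ is subcaloric, and
$\sup\phi_+(\cdot,t)\le\sup V(\cdot,t_1)$ for $t_1<t$.
Letting $t_1\to-\infty$ we get $\phi\le0$.
The last assertion follows from the same formula.
\qed

\vskip3mm
{\it Integral identities.\/}
Set
$$ I:=\g{u\,y\cdot\nabla v},\qquad J:=\g{v\,y\cdot\nabla u},\qquad
   K:=\alpha I-\beta J ,$$
so that $\g{huv}=-I-J$. For a polynomial $\varphi$, testing the equations in
(\ref{R}) with $\varphi v$ and $\varphi u$ gives
\begin{equation} \label{test}
\begin{aligned}
 \g{\varphi v^{p+1}}&=\g{\varphi\nabla u\cdot\nabla v
   +v\nabla\varphi\cdot\nabla u+\alpha\varphi uv+\varphi vu_s},\\
 \g{\varphi u^{q+1}}&=\g{\varphi\nabla u\cdot\nabla v
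   +u\nabla\varphi\cdot\nabla v+\beta\varphi uv+\varphi uv_s}.
\end{aligned}
\end{equation}
Taking $\varphi=1$ and $\varphi=|y|^2$ we obtain
\begin{align}
 \g{W}&=\delta\g{\nabla u\cdot\nabla v}+\g{\alpha uv_s-\beta vu_s},
 \label{W0}\\
 \g{|y|^2W}&=\delta\g{|y|^2\nabla u\cdot\nabla v}+2K
   +\g{|y|^2(\alpha uv_s-\beta vu_s)}. \label{W2}
\end{align}
Next test the equations with $y\cdot\nabla v$ and $y\cdot\nabla u$,
respectively, and add them. By (\ref{rel}), the result is
$$ \g{u_s\,y\cdot\nabla v+v_s\,y\cdot\nabla u}+\g{(2-h)\nabla u\cdot\nabla v}
  +\alpha I+\beta J+\frac1\gamma\g{h(\alpha u^{q+1}+\beta v^{p+1})}=0 .$$
Multiply by $\gamma$ and use (\ref{test}) with $\varphi=h$.
The coefficients of $I$ and $J$ become
$\gamma\alpha-\alpha-2\alpha\beta=\delta\alpha$ and
$\gamma\beta-\beta-2\alpha\beta=-\delta\beta$. Therefore
\begin{equation} \label{Poh}
 \g{(\mu+\tfrac12|y|^2)\nabla u\cdot\nabla v}+\delta K
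 =-\gamma\g{u_s\,y\cdot\nabla v+v_s\,y\cdot\nabla u}
  -\g{h(\alpha uv_s+\beta vu_s)} .
\end{equation}
If $(u,v)$ does not depend on $s$, we eliminate $K$ by (\ref{W2}) and find
\begin{equation} \label{key}
 2\mu\g{\nabla u\cdot\nabla v}+(1-\delta^2)\g{|y|^2\nabla u\cdot\nabla v}
 +\delta\g{|y|^2W}=0 .
\end{equation}

{\it The linearized equation.\/}
Set $Q:=qu^{q-1}$ and $\kappa:=\nabla Q/Q$. Then
\begin{equation} \label{defS}
 S:=(\partial_s+\cL+1-\delta)Q
   =(q-1)Q\Bigl(\frac{v^p}u+(2-q)\frac{|\nabla u|^2}{u^2}\Bigr).
\end{equation}
For functions $b,b'$ define
$$ d(b,b'):=\frac{S\,bb'}{Q^2}
   +\frac2Q(\nabla b-b\kappa)\cdot(\nabla b'-b'\kappa).$$
If $(\partial_s+\cL+k)b=Qa$ and $(\partial_s+\cL+k')b'=Qa'$, then the product
rule, applied to $Q\cdot(b/Q)\cdot(b'/Q)$, yields
\begin{equation} \label{lin}
 (\partial_s+\cL+k+k'-1+\delta)\frac{bb'}Q=ab'+a'b-d(b,b').
\end{equation}
This applies to $(a,b,k)=(u_{y_i},v_{y_i},\beta+\frac12)$ and to
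$(a,b,k)=(u_s,v_s,\beta)$. The form $d$ is nonnegative if $q\le2$.
The energy of \cite{GPWY} exploits the same convexity, for the time derivative
in the original variables.

\vskip3mm
{\it Hardy inequalities.\/}
Let $j\in\{0,2\}$ and $\lambda\in\R$. Expanding
$\g{|y|^j|\nabla\phi+\phi\xi|^2}\ge0$ with $\xi=\lambda y/|y|^2$
(here $n\ge3$) and with $\xi=-y/4$, we get
\begin{align}
 \g{|y|^j|\nabla\phi|^2}&\ge
  \g{\bigl(\lambda(n+j-2-\lambda)-\tfrac\lambda2|y|^2\bigr)|y|^{j-2}\phi^2},
 \label{H1}\\
 \g{|y|^j|\nabla\phi|^2}&\ge
  \g{\bigl(\tfrac1{16}|y|^2-\tfrac14(n+j)\bigr)|y|^{j}\phi^2}
 \label{H2}
\end{align}
for smooth $\phi$ of polynomial growth.

\vskip5mm
{\it Proof of Theorem~\ref{thm1}.\/}
Let $(u,v)\ne(0,0)$ be a bounded nonnegative solution of (\ref{P}).
By the strong maximum principle $u,v>0$.
If $m\ge\max(2\alpha,n-2)$ then $(\cL+\alpha)|y|^{-m}\le0$, so that
$u\ge c|y|^{-m}$ for $|y|\ge1$ by the maximum principle.
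Consequently, all integrands in this proof have polynomial growth. Put
$$ D_0:=\g{\nabla u\cdot\nabla v},\qquad D_2:=\g{|y|^2\nabla u\cdot\nabla v}.$$

If $\delta=0$, then (\ref{W0}) gives $W\equiv0$, hence $u=v$, and
(\ref{key}) gives $\nabla u\equiv0$.
If $\delta>0$, then $D_0=\g{W}/\delta\ge0$.
In view of (\ref{key}) and the Comparison Lemma, $(u,v)$ is constant provided
\begin{equation} \label{crit}
 2\mu D_0+(1-\delta^2)D_2\ge0 .
\end{equation}
Since $\mu\ge0$ and $\delta\le1$, it is sufficient to prove $D_2\ge0$.
Our assumptions give $\gamma\ge5/2$. We distinguish two cases.

\vskip2mm
Case (a): $\sigma\ge7/10$. Set
$$ \theta:=\frac v{\ell u^\sigma}\in(0,1],\qquad \omega:=\ell u^{1+\sigma},
   \qquad X:=\frac{\nabla u}u,\qquad Y:=\nabla\theta .$$
Then $\nabla u\cdot\nabla v=\omega(\sigma\theta|X|^2+X\cdot Y)$.
Consider $\Psi:=\omega\psi(\theta)$ as a function of $(u,v)$.
It satisfies $\alpha u\Psi_u+\beta v\Psi_v=(\alpha+\beta)\Psi$,
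and the chain rule gives
\begin{equation} \label{Psi}
 (\cL+\alpha+\beta)\Psi
 =u^{q+1}\Bigl(\frac{1+\sigma}\sigma\,\theta^p\psi+(1-\theta^{p+1})\psi'\Bigr)
  -H_\psi ,
\end{equation}
where
$$\begin{aligned}
 H_\psi&:=\Psi_{uu}|\nabla u|^2+2\Psi_{uv}\nabla u\cdot\nabla v
          +\Psi_{vv}|\nabla v|^2\\
 &\phantom{:}=\omega\Bigl(\sigma\bigl((1+\sigma)\psi+(1-\sigma)\theta\psi'\bigr)|X|^2
   +2\psi'X\cdot Y+\psi''|Y|^2\Bigr).
\end{aligned}$$
Let $\psi=k(1-\theta)^j$ with $k>0$ and $j\in\{1,2\}$.
Since $1-\theta^{p+1}\ge(p+1)\theta^p(1-\theta)$ and $1+1/\sigma\le p+1$,
the first term on the right of (\ref{Psi}) is nonpositive. Therefore
\begin{equation} \label{Psi2}
 -\g{\varphi H_\psi}\ge\g{\Psi\,(\cL+\alpha+\beta)\varphi}
 \qquad\hbox{for every polynomial }\ \varphi\ge0 .
\end{equation}

Choose $\psi=\frac5{4\sigma}\eta^2$, where $\eta:=1-\theta$. Then
$|\nabla\sqrt\Psi|^2=\frac{5\omega}{4\sigma}|\frac{1+\sigma}2\eta X-Y|^2$ and
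$$ 2\nabla u\cdot\nabla v+H_\psi-\tfrac85|\nabla\sqrt\Psi|^2
   =\omega\bigl(a_{11}|X|^2+2a_{12}X\cdot Y+a_{22}|Y|^2\bigr),$$
where
$$\begin{gathered}
 a_{11}=2\sigma\theta-\frac52(1-\sigma)\theta\eta
        +\frac{(1+\sigma)(3\sigma-2)}{4\sigma}\eta^2,\\
 a_{12}=\theta+\frac{4\sigma-3}{2\sigma}\eta,\qquad a_{22}=\frac1{2\sigma}.
\end{gathered}$$
Using $\theta=\theta^2+\theta\eta$ we find
$$ a_{11}a_{22}-a_{12}^2=(1-\sigma)\Bigl(\frac{7}{4\sigma}\theta\eta
   +\frac{29\sigma-20}{8\sigma^2}\eta^2\Bigr)\ge0 .$$
Thus the quadratic form is nonnegative.
Multiply it by $|y|^2$ and integrate.
Inequality (\ref{Psi2}) with $\varphi=|y|^2$ and inequality (\ref{H1}) with
$j=2$, $\lambda=5/2$ give
$$\begin{aligned}
 2D_2&\ge\tfrac85\g{|y|^2|\nabla\sqrt\Psi|^2}+\g{(\gamma|y|^2-2n)\Psi}\\
     &\ge\g{\bigl(2(n-5)+(\gamma-2)|y|^2\bigr)\Psi}\ge0 .
\end{aligned}$$

\vskip2mm
Case (b): $\sigma<7/10$.
Since $(1+\sigma)\alpha\ge3/2$, we have $\alpha>15/17$, and (\ref{rel}) implies
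$$ q-1=\frac1\alpha-(1-\sigma)<\frac{17}{15}-\frac3{10}=\frac56 .$$
Hence $2-q\ge(q-1)/5$, and $S\ge Q|\kappa|^2/5$ by (\ref{defS}).
Set $w:=\nabla v$ and $E_{ij}:=v_{y_iy_j}-w_i\kappa_j$.
Apply (\ref{lin}) with $b=b'=w_i$, sum over $i$ and test with $|y|^2$.
This yields
\begin{equation} \label{caseb}
 2D_2\ge\g{Q^{-1}\Bigl(2|y|^2|E|^2
  +\bigl(\tfrac15|y|^2|\kappa|^2+\gamma|y|^2-2n\bigr)|w|^2\Bigr)}.
\end{equation}
To absorb the term containing $-2n$ we use the fact that $w$ is a gradient.
Consider the vector field
$$ \xi:=Q^{-1}\bigl(4|w|^2y-3(y\cdot w)w\bigr).$$
The symmetry of $D^2v$ gives
$$ Q\,{\rm div}\,\xi=\sum_{i,j}E_{ij}M_{ij}+(\kappa\cdot y+4n-3)|w|^2,\qquad
   M_{ij}:=5w_iy_j-3(y\cdot w)\delta_{ij},$$
where $\delta_{ij}$ is the Kronecker symbol.
We have $Q\,y\cdot\xi\le4|y|^2|w|^2$ and
$$ |M|^2=25|y|^2|w|^2+(9n-30)(y\cdot w)^2\le(9n-5)|y|^2|w|^2 .$$
Add $0=\g{{\rm div}\,\xi-\frac12y\cdot\xi}$ to (\ref{caseb}) and use
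$$ 2|y|^2|E|^2+\sum_{i,j}E_{ij}M_{ij}\ge-\frac{9n-5}8|w|^2,\qquad
   \frac15|y|^2|\kappa|^2+\kappa\cdot y\ge-\frac54 .$$
We arrive at
$$ 2D_2\ge\g{\Bigl(\frac{7n-29}8+(\gamma-2)|y|^2\Bigr)\frac{|w|^2}Q}\ge0 .$$
This completes the proof.
\qed

\vskip5mm
{\it Proof of Theorem~\ref{thm2}.\/}
The reduction to (\ref{crit}) and inequality (\ref{Psi2}) are valid for all
$n$ and $\sigma$. In case (i) we have $D_2\ge0$, and in case (ii) we have
$\delta=1$, so that (\ref{crit}) holds.

Consider case (iii). If $\alpha+\beta\ge3/2$ and $n<5$, we regard $(u,v)$ as a
solution in $\R^5$ and apply Theorem~\ref{thm1}.
If $\alpha+\beta\ge n/2$, we take $\psi=1-\theta$ and $\varphi=2\mu+|y|^2$ in
(\ref{Psi2}). Then
$$\begin{gathered}
 2\nabla u\cdot\nabla v+H_\psi=\sigma(1+\sigma)\omega|X|^2\ge0,\\
 (\cL+\alpha+\beta)\varphi=\gamma|y|^2+2\gamma\bigl(2(\alpha+\beta)-n\bigr)\ge0 .
\end{gathered}$$
Consequently, $2\mu D_0+D_2\ge0$. Since $D_0\ge0$, this implies (\ref{crit}).
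\qed

\section{Proofs of Theorems~\ref{thm3}, \ref{thm4} and \ref{thm5}}
\label{sec-anc}

{\it Proof of Theorem~\ref{thm3}.\/}
By Theorems~\ref{thm1} and \ref{thm2} and the Schauder estimates, there are
$s_k\to-\infty$ such that $(u,v)(\cdot,s_k)$ converges in $C^2_{loc}$ either to
$(0,0)$ or to $(u_*,v_*)$.

First we exclude the limit $(0,0)$. Set $m(s):=\g{u^2}$ and
$P:=\ell^pu^{1/\alpha}$. The Comparison Lemma gives $v^p\le Pu$, hence
$$ \tfrac12m'+\g{|\nabla u|^2}+\alpha m\le\g{Pu^2}.$$
Since $P$ is bounded, (\ref{H2}) with $j=0$ provides $R$ such that the region
$|y|>R$ contributes at most $\g{|\nabla u|^2}+\alpha m/2$ to the right-hand
side. Since $\nabla u$ is bounded, there is $m_0>0$ such that $P\le\alpha/2$
for $|y|\le R$ whenever $m\le m_0$. Thus $m'\le0$ whenever $m\le m_0$.
If $m(s_k)\to0$, it follows that $m\equiv0$, which is false.

Therefore the limit is $(u_*,v_*)$. We will show that $u$ is convex in $y$ by
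comparing second derivatives with the time derivative.
A related comparison, which goes back to Huisken's work on mean convex
self-shrinkers, is used for scalar profiles in \cite{CH}.
Consider the cooperative linear system
\begin{equation} \label{coop}
 (\partial_s+\cL+\alpha+1)\zeta_1=pv^{p-1}\zeta_2,\qquad
 (\partial_s+\cL+\beta+1)\zeta_2=qu^{q-1}\zeta_1 .
\end{equation}
The rescaled time derivative $(\Delta u+v^p,\Delta v+u^q)$ of $(U,V)$ is a
bounded solution of (\ref{coop}). Since $p,q\ge1$, the pair $(u_{ee},v_{ee})$
is a bounded supersolution for every unit vector $e$. Fix $\eps>0$ and set
$$ \zeta:=(u_{ee},v_{ee})+\eps(\Delta u+v^p,\Delta v+u^q).$$
Then $\zeta$ is a bounded supersolution, and
$\zeta(\cdot,s_k)\to\eps(\alpha u_*,\beta v_*)$ locally uniformly.

Let $\cU(s,s')$, $s\ge s'$, be the solution operator of (\ref{coop}) on
continuous functions of at most exponential growth. It preserves order.
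Put $\one:=(1,1)$ and $\phi(y):=e^{|y|}$.
The coefficients $pv^{p-1}$ and $qu^{q-1}$ are bounded, and Mehler's formula
gives $e^{-\cL}\phi\le C\exp(|y|/\sqrt e)$.
By comparison, there are $c_0,C_0>0$ independent of $s$ such that
$$ \cU(s,s-1)\one\ge c_0\one,\qquad
   \cU(s,s-1)(\phi\one)\le C(e^{-\cL}\phi)\one
   \le\bigl(\tfrac12c_0\phi+C_0\bigr)\one .$$
Fix $(y_0,s_0)$. For $s\le s_0$, let $a(s)$ and $b(s)>0$ be the first
components of $\cU(s_0,s)(\phi\one)$ and $\cU(s_0,s)\one$ at $y_0$. Then
$$ a(s-1)\le\tfrac12c_0a(s)+C_0b(s),\qquad b(s-1)\ge c_0b(s).$$
The quotient $a/b$ is bounded on $[s_0-1,s_0]$, so these inequalities show
that $a/b\le M$ on $(-\infty,s_0]$ for some $M>0$.

Set $\nu:=\frac12\eps\min(\alpha u_*,\beta v_*)$. For large $k$ we have
$\zeta(\cdot,s_k)\ge\nu(1-\phi/M)\one$ in all of $\R^n$. Hence
$$ \zeta_1(y_0,s_0)\ge\nu\bigl(b(s_k)-a(s_k)/M\bigr)\ge0 .$$
Letting $\eps\to0$ we obtain $u_{ee}\ge0$ everywhere.
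A bounded convex function is constant, so $u$ does not depend on $y$,
and neither does $v$ by the first equation in (\ref{R}).
Now $U'=V^p$ and $V'=U^q$. The first integral
$\alpha U^{q+1}-\beta V^{p+1}$ tends to zero as $t\to-\infty$.
Thus $V=\ell U^\sigma$ and $U'=\ell^pU^{1+1/\alpha}$, which gives (\ref{ODE}).
\qed

\vskip5mm
{\it Proof of Theorem~\ref{thm4}.\/}
In both cases $q\le2$, so the last assertion follows from (\ref{univ}).
By Theorem~\ref{thm3}, it is sufficient to find a blow-down limit with
$v_s\equiv0$, because then $u^q=\cL v+\beta v$ is independent of $s$ as well.
Such a limit exists if
\begin{equation} \label{goal}
 \liminf_{L\to\infty}\frac1L\int_{-L}^0\g{v_s^2}\,ds=0 .
\end{equation}
Indeed, (\ref{goal}) provides intervals of length $2k$ in $(-\infty,-k)$ over
which the integral of $\g{v_s^2}$ is less than $1/k$.

Every function $F$ integrated below has bounded averages
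$L^{-1}\int_{-L}^0\g{F}\,ds$.
Fix a sequence $L\to\infty$ along which all these finitely many averages
converge, and denote the limits by $\av{F}$.
If $\g{F}$ is bounded in $s$, then $\av{F_s}=0$.
Set $Z:=v_s$ and $\Lambda_j:=\av{|y|^juZ}$ for $j=0,2$. The identity
\begin{equation} \label{energy}
 \frac d{ds}\g{\nabla u\cdot\nabla v+\beta uv-\frac{u^{q+1}}{q+1}
   -\frac{v^{p+1}}{p+1}}=-2\g{u_sZ}-\delta\g{uZ}
\end{equation}
implies
\begin{equation} \label{E}
 2\av{u_sZ}=-\delta\Lambda_0 .
\end{equation}

If $q=1$, then $\delta=1$ and $u=Z+\cL v+\beta v$, so that
$\Lambda_0=\av{Z^2}$. Moreover, (\ref{lin}) gives
$\av{u_sZ}=\av{\beta Z^2+|\nabla Z|^2}\ge0$.
Hence (\ref{E}) implies (\ref{goal}).

Next let $2\gamma\ge n_0$. Adding dummy variables, we may assume
$n\le2\gamma<n+1$. Then $n$ is large, $\alpha\ge(n-2)/4\ge2$, and
$q-1\le1/2\le\sigma$ by (\ref{rel}).
From now on, $c$ and $C$ denote positive absolute constants.
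Set $w:=\nabla v$ and
$$\begin{gathered}
 \cA:=\av{d(Z,Z)+\gamma Z^2/Q},\qquad
 \cB:=\av{|y|^2\textstyle\sum_i\bigl(d(w_i,w_i)+\gamma w_i^2/Q\bigr)},\\
 \cW:=\av{|y|^2W},\qquad D_j:=\av{|y|^j\nabla u\cdot\nabla v},\qquad
 R:=\av{u_s\,y\cdot\nabla v+Z\,y\cdot\nabla u}.
\end{gathered}$$

We check that $\cA$ and $\cB$ are finite and that (\ref{lin}) can be
integrated. The function $V$ is positive, and $D^2V$ and $V_{tt}$ are bounded on
$\R^n\times[-2,-\frac12]$, uniformly over all rescalings.
By Taylor's formula, $(|\nabla V|^2+V_t^2)/V$ is uniformly bounded at $t=-1$.
Since $v\le\ell u^\sigma$ and $q-1\le\sigma$, it follows that
$(Z^2+|w|^2)/Q=O(1+|y|^2)$, uniformly in $s$.
Test (\ref{lin}) with cut-off polynomials, moving all derivatives onto the
test function. As $d\ge0$, we see that all Gaussian moments of $d(Z,Z)$ and
$d(w_i,w_i)$ have bounded integrals over time intervals of unit length.

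\vskip2mm
Step 1: consequences of (\ref{lin}).
Since $q\le3/2$ we have $S\ge Q|\kappa|^2$, hence
$$ d(b,b)\ge|\nabla(b/\sqrt Q)|^2,\qquad 2d(b,b)\ge|\nabla b|^2/Q .$$
Use (\ref{H1}) with $\lambda=(n+j-2)/2$, (\ref{H2}) and $\gamma\ge(n+2)/4$.
We get
\begin{equation} \label{norms}
\begin{gathered}
 \av{(n^2|y|^{-2}+|y|^2)Z^2/Q}\le C\cA,\qquad
 \av{(n^2+|y|^4)|w|^2/Q}\le C\cB,\\
 \av{|y|^2(\Delta v)^2/Q}\le2n\cB .
\end{gathered}
\end{equation}
Now test (\ref{lin}) for the pair $(Z,Z)$ with $1$, for $(w_i,w_i)$ with $1$
and $|y|^2$, and for $(Z,w_i)$ with $y_i$. This gives $D_0\ge0$ and
$$\begin{gathered}
 2\av{u_sZ}=\cA-2\av{Z^2/Q},\qquad 2D_2=\cB-2n\av{|w|^2/Q},\\
 R=\av{\textstyle\sum_iy_i\bigl(d(Z,w_i)+(\gamma-1)Zw_i/Q\bigr)}.
\end{gathered}$$
For large $n$ we conclude that
\begin{equation} \label{coerc}
 2\av{u_sZ}\ge\cA/2,\qquad D_2\ge\cB/4,\qquad |R|\le\sqrt{\cA\cB}.
\end{equation}

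\vskip2mm
Step 2: the term without sign is small.
Set $\hat u:=(v/\ell)^{1/\sigma}$ and $z:=u-\hat u$.
By the Comparison Lemma, $0\le z\le u$ and
$W=\alpha(u^{q+1}-\hat u^{q+1})\ge\alpha u^qz$. Therefore
\begin{equation} \label{z}
 \av{|y|^2u^qz}+\av{|y|^2Qz^2}\le C\cW/n .
\end{equation}
Since $\hat u$ is a function of $v$ alone, we have $\Lambda_j=\av{|y|^jzZ}$.
Thus (\ref{norms}) and (\ref{z}) give
$$ |\Lambda_0|\le Cn^{-3/2}\sqrt{\cW\cA},\qquad
   |\Lambda_2|\le Cn^{-1/2}\sqrt{\cW\cA}.$$
Together with (\ref{E}) and (\ref{coerc}), this implies
\begin{equation} \label{small}
 \cA\le C\delta^2n^{-3}\cW,\qquad |\Lambda_0|\le C\delta n^{-3}\cW,\qquad
 |\Lambda_2|\le C\delta n^{-2}\cW .
\end{equation}

\vskip2mm
Step 3: $\delta^2\cB\le C\cW$.
Let $\bar K$ be the time average of $K=(\alpha+\beta)I+\beta\g{huv}$.
Since $\beta\nabla(\hat uv)=(\alpha+\beta)\hat u\nabla v$, the contribution of
$\hat u$ to this expression vanishes. Hence
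$$ \bar K=(\alpha+\beta)\av{z\,y\cdot w}+\beta\av{hzv}
   \ge(\alpha+\beta)\av{z\,y\cdot w}-\tfrac12\av{|y|^2z\,\beta v}.$$
Insert $\beta v=u^q-Z+\Delta v-\frac12y\cdot w$ into the last term.
The Cauchy--Schwarz inequality, (\ref{norms}), (\ref{z}) and (\ref{small})
yield $\bar K\ge-C(\cW+\sqrt{\cW\cB})$. On the other hand, (\ref{W2}) gives
\begin{equation} \label{W2av}
 \cW=\delta D_2+2\bar K+(\gamma-1)\Lambda_2 .
\end{equation}
Consequently, $\delta\cB\le C(\cW+\sqrt{\cW\cB})$, and the claim follows.

\vskip2mm
Step 4: conclusion. Average (\ref{Poh}) and eliminate $\bar K$ by
(\ref{W2av}):
$$ 2\mu D_0+(1-\delta^2)D_2+\delta\cW
   =-2\gamma R-2\delta n\Lambda_0+\delta\gamma\Lambda_2 .$$
By (\ref{coerc}), Step~3 and $1-\delta^2+\delta^3\ge1/2$, the left-hand side
is at least $c(\cB+\delta\cW)$.
By (\ref{coerc}) and (\ref{small}), the right-hand side is at most
$$ C\delta n^{-1/2}\sqrt{\cW\cB}+C\delta\cW/n\le Cn^{-1/2}(\cB+\delta\cW).$$
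If $n_0$ is large enough, then $\cB=\delta\cW=0$, and $\cA=0$ by
(\ref{small}). Since $Q$ is bounded, this proves (\ref{goal}).
\qed

\vskip5mm
{\it Proof of Theorem~\ref{thm5}.\/}
Suppose that the assertion is false for some $\eps>0$.
Then for each $k$ there is a solution $(U_k,V_k)$, with final time $T^k$,
which violates one of the inequalities at a point $(x_k,t_k)$ admissible for
$\eta=1/k$. Set $\lambda_k:=\sqrt{T^k-t_k}$ and consider
$$ \bigl(\lambda_k^{2\alpha}U_k,\ \lambda_k^{2\beta}V_k\bigr)
   (x_k+\lambda_kx,\ T^k+\lambda_k^2t).$$
The domains of these solutions exhaust $\R^n\times(-\infty,0)$.
By (\ref{univ}) and the Schauder estimates, a subsequence converges in
$C^{2,1}_{loc}$ to a nonnegative ancient solution $(U,V)$ satisfying
(\ref{typeI}) with $T=0$.
By the strong maximum principle and uniqueness, this solution is either zero
or positive. In the second case it has the form (\ref{ODE}) with $T^*\ge0$,
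by Theorem~\ref{thm4}.
In both cases $U\le u_*$, $V\le v_*$, $U_t=V^p$ and $V_t=U^q$ at the point
$(0,-1)$. This contradicts the choice of $(x_k,t_k)$.
\qed

\begin{thebibliography}{99}

\bibitem{AHV} D. Andreucci, M.A. Herrero and J.J.L. Vel\'azquez,
Liouville theorems and blow up behaviour in semilinear reaction diffusion
systems, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 14 (1997), 1--53.

\bibitem{BQ} C.J. Budd and Y.-W. Qi,
The existence of bounded solutions of a semilinear elliptic equation,
J. Differential Equations 82 (1989), 207--218.

\bibitem{CH} K. Choi and J. Huang,
Self-similar solutions of semilinear heat equations with positive speed,
arXiv:2403.16641.

\bibitem{GNZ} T.-E. Ghoul, V.T. Nguyen and H. Zaag,
Construction and stability of blowup solutions for a non-variational
semilinear parabolic system, arXiv:1610.09883.

\bibitem{GK} Y. Giga and R.V. Kohn,
Asymptotically self-similar blow-up of semilinear heat equations,
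Comm. Pure Appl. Math. 38 (1985), 297--319.

\bibitem{GPWY} Y. Guo, S. Peng, W. Wang and T. Yuan,
The parabolic Lane--Emden conjecture for $n\ge6$, arXiv:2612.25960.

\bibitem{MZ} F. Merle and H. Zaag,
Optimal estimates for blowup rate and behavior for nonlinear heat equations,
Comm. Pure Appl. Math. 51 (1998), 139--196.

\bibitem{NNP} Q.A. Ng\^o, V.H. Nguyen and Q.H. Phan,
A pointwise inequality for a biharmonic equation with negative exponent and
related problems, Nonlinearity 31 (2018), 5484--5499.

\bibitem{OA} OpenAI,
The subcritical H\'enon--Lane--Emden conjecture, preprint, September 2026.

\bibitem{Q16} P. Quittner,
Liouville theorems for scaling invariant superlinear parabolic problems with
gradient structure, Math. Ann. 364 (2016), 269--292.

\bibitem{Q21} P. Quittner,
Optimal Liouville theorems for superlinear parabolic problems,
Duke Math. J. 170 (2021), 1113--1136.

\bibitem{S} Ph. Souplet,
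The proof of the Lane--Emden conjecture in four space dimensions,
Adv. Math. 221 (2009), 1409--1427.

\bibitem{Z} H. Zaag,
A Liouville theorem and blowup behavior for a vector-valued nonlinear heat
equation with no gradient structure,
Comm. Pure Appl. Math. 54 (2001), 107--133.

\end{thebibliography}

\end{document}
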